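# Sharp relative freeness of adjoint bundles on log canonical pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\colon X\to Z$ be a projective morphism, $(X,\Delta)$ a log canonical pair, and $L$, $M$ Cartier divisors with $L$ $f$-ample and $M-(K_X+\Delta)-tL$ $f$-nef. We prove that $M$ is $f$-generated along every fibre of dimension less than $t$. For klt pairs, the same holds along fibres of dimension $t$ that are larger than the general fibre. Both bounds are sharp. This extends the Andreatta–Wiśniewski spannedness theorem from adjoint contractions to all projective morphisms, and proves their conjecture on jumping fibres.

## 1. Introduction

We work over $\mathbb C$. A *pair* $(X,\Delta)$ is a normal variety with an effective $\mathbb R$-divisor such that $K_X+\Delta$ is $\mathbb R$-Cartier. A Cartier divisor $M$ is *$f$-generated at $x$* if $f^*f_*\mathcal O_X(M)\to\mathcal O_X(M)$ is surjective at $x$.

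### Previous results

Let $X$ be log terminal, $L$ an ample line bundle, and $f\colon X\to Z$ a contraction supported by $K_X+rL$. Andreatta and Wiśniewski [AW1] proved that $L$ is $f$-generated along a fibre $F$ if $\dim F<r+1$, or if $f$ is birational and $\dim F\le r+1$. Fujino [F2] extended the first case to log canonical (lc) and quasi-log canonical pairs, still assuming that the adjoint divisor is numerically $f$-trivial.

Conjecture 1.13 of [AW2] predicts the same conclusion whenever
$$\dim X-\dim Z<\dim F\le r+1 .$$
Kachi [Kac] proved it for elementary contractions from smooth fourfolds to threefolds. See also [AM, §3.3].

Since $L\equiv_f K_X+(r+1)L$, these are statements of Fujita type. For an arbitrary projective morphism from a manifold, Takayama [Ty] proved a bound of Angehrn–Siu type [AS]. For a smooth projective $n$-fold over a point, Han [Ha] obtained a linear bound, and OpenAI [OAI] then proved Fujita's conjecture that $K_X+mL$ is free for $m\ge n+1$. The stronger form of that conjecture, in terms of intersection numbers (see [He]), was proved for quasi-log canonical curves and surfaces by Fujino and Liu [FL].

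### New results

**Theorem 1.** Let $f\colon X\to Z$ be a projective morphism of varieties and $(X,\Delta)$ a pair that is lc at a closed point $x$. Let $F$ be the fibre through $x$ and $d=\dim_xF$. Let $L,M$ be Cartier divisors and $t>0$ a real number, with $L$ $f$-ample and $M-(K_X+\Delta)-tL$ $f$-nef. Then $M$ is $f$-generated at $x$ in each of the following cases:

- (a) $t>d$;
- (b) $t=d$, and $L^d\cdot V\ge2$ for every $d$-dimensional component $V$ of $F$ through $x$;
- (c) $t=d$, the pair is klt at $x$, and $d>\dim X-\dim f(X)$.

Taking $M=mL$ and $t=r+m$ gives the following.

**Corollary.** Let $f\colon X\to Z$ be projective and surjective, $(X,\Delta)$ lc, and $L$ an $f$-ample Cartier divisor with $-(K_X+\Delta+rL)$ $f$-nef. Let $F$ be a fibre and $m$ an integer. Then $mL$ is $f$-generated along $F$ if $\dim F<r+m$. If the pair is klt, the same holds when $\dim X-\dim Z<\dim F\le r+m$.

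The case $m=1$ contains the main theorem of [AW1] and Fujino's theorem for lc pairs, and it proves Conjecture 1.13 of [AW2]. Theorem 1 itself makes no assumption on the sign of $K_X+\Delta$. It extends [OAI] to singular varieties and to morphisms. It is stronger even for a smooth projective $n$-fold: $K_X+nL$ is free unless $L^n=1$. We do not treat quasi-log schemes.

We deduce Theorem 1 from a numerical statement.

**Theorem 2.** Let $f\colon X\to Z$ be a projective morphism of varieties and $(X,\Delta)$ a pair that is lc at a closed point $x$. Let $W_0$ be the minimal lc centre through $x$, with $W_0=X$ if the pair is klt at $x$. Put
$$F_0=W_0\cap f^{-1}(f(x)),\qquad d=\dim_xF_0 .$$
Let $M$ be Cartier and $N$ an $f$-ample $\mathbb Q$-Cartier $\mathbb Q$-divisor, with $M-(K_X+\Delta)-N$ $f$-nef. Assume that
$$N^{\dim V}\cdot V\ge d^{\dim V}$$
for every positive-dimensional subvariety $V\subset F_0$ through $x$. If $d>0$, assume also one of the following:

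- (i) the inequality is strict when $\dim V=d$;
- (ii) $d>\dim W_0-\dim f(W_0)$.

Then $M$ is $f$-generated at $x$.

When $Z$ is a point, this gives the intersection-number form of Fujita's freeness conjecture for lc pairs in every dimension.

*Theorem 2 implies Theorem 1.* Take $N=t'L$, with $t'\in(d,t]$ rational in case (a) and $t'=d$ otherwise. Then $N^{\dim V}\cdot V\ge (t')^{\dim V}$ for all $V\subset F$. If $t'>\dim_xF_0$, then (i) holds. Otherwise $t'=d=\dim_xF_0$; then (b) gives (i), and (c) gives (ii). ∎

**Sharpness.** The divisor $K_{\mathbb P^d}+dL$, with $L$ a hyperplane, shows that (a) fails for $t=d$. Next, let $f$ be the blow-up of the origin of $\mathbb A^{d+1}$, with exceptional divisor $E$. Take $L=-E$, $M=E$ and $\Delta=(1-\varepsilon)E$ with $0\le\varepsilon<1$. Then $M-(K_X+\Delta)\equiv_f(d-\varepsilon)L$, and $M$ is not $f$-generated along $E$. So in (c) one can neither lower $t$ nor replace klt by lc.

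### Method and credit

Cutting an lc centre inside the fibre by divisors from the base is the method of [AW1], after Kollár. From [OAI] we take the idea of minimizing an exponential sum of vanishing orders over flags and valuations, and of excluding positive-dimensional centres by a tangential variation and the Brunn–Minkowski inequality. No result of [OAI] is assumed. There are three further ingredients.

1. A minimizer defines an honest lc pair, even when the problem is posed on a singular lc centre (Lemma 6). The proof adapts the summation formula of Mustață and Takagi [Mu, Tk], used as in Xu–Zhuang [XZ].
2. More than a fraction $1/(n+1)$ of the resulting divisor misses $x$ and can be discarded. This lowers the bound from $n+1$ to $n$. Bases adapted to two filtrations are used similarly in [AZ, LXZ].
3. A jumping fibre forces an algebraic relation over the base, which gives a strict gain in the borderline case (§5.3).

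## 2. Preliminaries

We write $A_\Delta(E)$ for the log discrepancy of a prime divisor $E$ over $X$. Centres are closed subvarieties. For a log resolution $g\colon Y\to X$ we write $K_Y+\Delta_Y=g^*(K_X+\Delta)$. A *stratum* of an snc pair is the ambient variety or a component of an intersection of coefficient-one divisors.

An *$\mathbb R$-ideal* is a formal product $\mathfrak a=\prod\mathfrak a_i^{c_i}$ of nonzero ideals with real $c_i\ge0$. The triple $(X,\Delta,\mathfrak a)$ is lc at $z$ if $A_\Delta(E)\ge\operatorname{ord}_E\mathfrak a$ for all $E$ whose centre contains $z$.

For a nonzero finite-dimensional space $U$ of sections of a line bundle, $\mathfrak a(U)$ denotes its base ideal. For a complete flag $\Phi=(U_1\subset\dots\subset U_h=U)$ put $\mathfrak a(\Phi)=\prod_i\mathfrak a(U_i)$.

We use the following standard results.

**(F1)** If a pair is lc at $x$, there is a smallest lc centre through $x$, where $X$ itself counts as an lc centre [F1, Theorem 9.1].

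**(F2)** (Ambro, Fujino; [F1, Theorem 6.3].) Let $Y$ be smooth, $B$ an snc $\mathbb R$-divisor with coefficients in $[0,1]$, $g\colon Y\to X$ projective, and $G$ Cartier on $Y$.

- If $G-(K_Y+B)$ is $g$-semiample, the support of every nonzero local section of $R^qg_*\mathcal O_Y(G)$ contains the image of a stratum of $(Y,B)$.
- If $f\colon X\to Z$ is projective and $G-(K_Y+B)$ is $\mathbb R$-linearly equivalent to the pull-back of an $f$-ample divisor, then $R^pf_*\big(g_*\mathcal O_Y(G)\big)=0$ for $p>0$.

**(F3)** (Inversion of adjunction [Kaw, FH].) Let $(X,S+B)$ be a pair, with $S$ a normal Cartier divisor not contained in $\operatorname{Supp}B$. If $(S,B|_S)$ is lc at a point, then so is $(X,S+B)$.

**(F4)** (Bertini.) Let $\mathfrak a=\prod\mathfrak a(U_i)^{c_i}$ with $U_i\subset H^0(X,L_i)$. Replace each $\mathfrak a(U_i)$ by the average of many general members of $|U_i|$. This gives an effective $D\sim_{\mathbb R}\sum c_iL_i$ with $\operatorname{ord}_ED\ge\operatorname{ord}_E\mathfrak a$ for all $E$. If $(X,\Delta,\mathfrak a)$ is lc at $x$, then so is $(X,\Delta+D)$, with the same lc centres through $x$.

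**Lemma 3.** Let $\mathcal P$ be a variety and $\mathfrak a$ an $\mathbb R$-ideal on $X\times\mathcal P$ whose factors are nonzero on every $X\times\{p\}$. Then the set of $(z,p)$ such that $(X,\Delta,\mathfrak a_p)$ is not lc at $z$ is closed.

*Proof.* A log resolution of the family restricts to a log resolution of the general fibre. By noetherian induction the set is constructible. So it suffices to consider a smooth pointed curve $(C,0)$ and a map $c\mapsto(z(c),p(c))$, and to show that being lc at $c=0$ implies being lc for general $c$.

Near $(z(0),0)\in X\times C$, replace $\mathfrak a$ by a divisor as in (F4), using general combinations of local generators. By (F3), the triple $(X\times C,\Delta\times C,\mathfrak a)$ is lc on a neighbourhood of this point. By generic smoothness, the general fibre is lc on that neighbourhood. ∎

**Lemma 4.** Let $f\colon X\to Z$ be projective with $Z$ affine and $\dim X>0$. Suppose that the pair $(X,\Gamma)$ is lc at $x$, that $\{x\}$ is an lc centre, and that $M$ is Cartier with $M-(K_X+\Gamma)$ $f$-ample. Then $M$ has a section not vanishing at $x$.

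*Proof.* Take a log resolution $g\colon Y\to X$ with a coefficient-one divisor $E$ mapping to $x$. Let $S$ be the sum of the other coefficient-one components of $\Gamma_Y$. Put $\mathcal J=g_*\mathcal O_Y(S-\lfloor\Gamma_Y\rfloor)$. This is an ideal sheaf, equal to $\mathfrak m_x$ near $x$.

By (F2) with boundary $S+\{\Gamma_Y\}$, we have $H^1(X,\mathcal J(M))=0$. Since $\mathbb C(x)$ is a direct summand of $\mathcal O_X/\mathcal J$, the claim follows. ∎

We also need two counting inequalities. For a finite set $I\subset\mathbb N^c$ put $\rho(I)=(c!\,\#I)^{1/c}$, and write $|\gamma|=\sum\gamma_i$. Then
$$\sum_{\gamma\in I}\Big(|\gamma|+\frac c2\Big)\ \ge\ \frac c{c+1}\,\rho(I)\,\#I. \tag{1}$$
Indeed, the left side is the integral of $\sum\xi_i$ over $I+[0,1]^c$. Among subsets of the positive orthant of the same volume, this integral is smallest for the simplex $\sum\xi_i\le\rho(I)$.

For nonempty $I$ and $I'$, the Brunn–Minkowski inequality applied to $I+[0,1]^c$ and $I'+[0,1]^c$ gives
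$$\rho\big(I+I'+\{0,1\}^c\big)\ \ge\ \rho(I)+\rho(I'). \tag{2}$$

## 3. Valuations over a minimal lc centre

In this section $X$ is quasi-projective, $(X,\Delta)$ is lc at $x$, and its minimal lc centre $W$ through $x$ is not $X$.

An ideal is *admissible* if it does not vanish identically on $W$. An $\mathbb R$-ideal is admissible if its factors are. It then has order zero along every divisor whose centre contains $W$.

An admissible $\mathfrak a$ is *mild* if $A_\Delta(E)>\operatorname{ord}_E\mathfrak a$ for every $E$ whose centre contains $x$ but not $W$. Equivalently, $(X,\Delta,\mathfrak a)$ is lc at $x$ and $W$ is still the minimal lc centre. This can be tested on a log resolution. The unit ideal is mild, and mildness persists after multiplying by a sufficiently small power of an admissible ideal.

Fix a projective log resolution $Y_0\to X$ of $(X,\Delta)$ and of the ideal of $W$. Let $T_j$ be the coefficient-one components of $\Delta_{Y_0}$ with image $W$. Write
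$$K_{T_j}+B_j=(K_{Y_0}+\Delta_{Y_0})|_{T_j}.$$
A stratum with image $W$ lies in a component of the preimage of $W$. By the snc property, that component is one of the divisors cutting out the stratum. Thus **every stratum with image $W$ lies in some $T_j$**. In particular, some $T_j$ exists.

A *good resolution* of finitely many admissible ideals is a projective log resolution $Y\to Y_0$ that is an isomorphism away from their zero loci. Every stratum of $(Y,\Delta_Y)$ whose image contains $x$ is then the strict transform of a stratum of $(Y_0,\Delta_{Y_0})$, because its image contains $W$.

Let $\mathcal V$ be the set of quasi-monomial valuations of the fields $\mathbb C(T_j)$, including the trivial ones. Let $A(v)$ be the log discrepancy with respect to $(T_j,B_j)$; see [JM].

Concretely, take a smooth birational model $T'\to T_j$ with crepant boundary $B'$, and a subvariety $C\subset T'$. Take parameters $t_1,\dots,t_l$ at the generic point of $C$ such that $B'=\sum b_i\operatorname{div}(t_i)$ there. The monomial valuation $v$ with weights $u_i>0$ has
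$$A(v)=\sum u_i(1-b_i).$$
Its centre $\operatorname{cen}(v)\subset W$ is the image of $C$. For admissible $\mathfrak a$, the value $v(\mathfrak a)$ is defined by pulling back to $T_j$. Put $\mathcal V_z=\{v\in\mathcal V:z\in\operatorname{cen}(v)\}$.

**Lemma 5.** Let $\mathfrak a$ be an admissible $\mathbb R$-ideal.

- (a) If $(X,\Delta,\mathfrak a)$ is lc at $z$, then $v(\mathfrak a)\le A(v)$ for all $v\in\mathcal V_z$. If equality holds, $\operatorname{cen}(v)$ is an lc centre of the triple.
- (b) If $\mathfrak a$ is not mild, there is a divisorial $v\in\mathcal V_x$ with $0<A(v)\le v(\mathfrak a)$.
- (c) Let $\mathfrak b_1,\dots,\mathfrak b_k$ be admissible ideals. If $\mathfrak a\cdot(\sum\mathfrak b_i)^c$ is mild, then $\mathfrak a\prod\mathfrak b_i^{c_i}$ is mild for some $c_i\ge0$ with $\sum c_i=c$.

*Proof.* Let $g\colon Y\to X$ be a good resolution, $\Theta$ the divisor of $\mathfrak a$ on $Y$, and $\Gamma=\Delta_Y+\Theta$. Let $T$ be the union of the strict transforms $T'_j$ of the $T_j$.

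(a) Over a neighbourhood of $z$, the snc divisor $(\Gamma-T_j')|_{T_j'}$ has coefficients at most one. The log discrepancy of $v$ with respect to it is $A(v)-v(\mathfrak a)$. This is nonnegative, and it vanishes only if the centre of $v$ on $T'_j$ is a stratum of $(Y,\Gamma)$.

For (b) and (c), shrink $X$ around $x$. We may assume that $(X,\Delta)$ is lc, that all its lc centres contain $x$, and that every component of the snc divisor on $Y$ meets $g^{-1}(x)$. Let $G$ be the union of the components $E$ of $\Gamma$ with coefficient at least one and $W\not\subset g(E)$. Then $\mathfrak a$ is mild exactly when $G$ is empty.

*Claim: for $\Sigma=G$ and for $\Sigma=G\cup T$, the set $\Sigma\cap g^{-1}(x)$ is connected or empty.*

Write $\lfloor\Gamma\rfloor=\Sigma'+S-P$, where the three divisors are effective without common components and $\operatorname{Supp}\Sigma'=\Sigma$. The divisor $P$ is exceptional. The components of $S$ have images containing $W$. Hence they do not occur in $\Theta$, and they have coefficient one in $\Delta_Y$.

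The image of every stratum of $(Y,S)$ therefore contains $W$. If $\Sigma=G\cup T$, it strictly contains $W$, because strata with image $W$ lie in $T$. In both cases, no such image lies in $g(\Sigma)$. Moreover
$$P-\Sigma'-(K_Y+S+\{\Gamma\})=-(K_Y+\Gamma)\sim_{\mathbb R,g}-\Theta$$
is $g$-semiample. By (F2), the connecting map $g_*\mathcal O_{\Sigma'}(P)\to R^1g_*\mathcal O_Y(P-\Sigma')$ is zero.

So $\mathcal O_X=g_*\mathcal O_Y(P)\to g_*\mathcal O_{\Sigma'}(P)$ is surjective. It factors through the subsheaf $g_*\mathcal O_{\Sigma'}$. Thus $\mathcal O_X\to g_*\mathcal O_{\Sigma'}$ is surjective, and Stein factorization proves the claim.

(b) Both $G$ and $T$ meet $g^{-1}(x)$. By the claim, some component $E$ of $G$ meets some $T_j'$ at a point over $x$. Let $v$ be the order along the component of $E\cap T'_j$ through that point. Then $A(v)=A_\Delta(E)>0$ and $v(\mathfrak a)=\operatorname{ord}_E\mathfrak a\ge A(v)$.

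(c) By induction we may take $k=2$. Choose $Y$ to resolve $\mathfrak b_1$, $\mathfrak b_2$ and $\mathfrak b_1+\mathfrak b_2$ as well. Then
$$\mathfrak b_i\mathcal O_Y=(\mathfrak b_1+\mathfrak b_2)\cdot\mathcal O_Y(-\Theta_i),$$
with $\Theta_1,\Theta_2$ effective and disjoint.

For $\lambda\in[0,c]$, let $G_\lambda$ be the divisor $G$ associated with $\mathfrak a\,\mathfrak b_1^\lambda\mathfrak b_2^{c-\lambda}$. By the mildness assumption, each component of $G_\lambda$ lies in $\Theta_1$ or in $\Theta_2$. Let $J_i$ be the set of $\lambda$ for which some component lies in $\Theta_i$.

The sets $J_i$ are closed, and they are disjoint by the claim. Also $0\notin J_1$ and $c\notin J_2$. So they do not cover $[0,c]$, and some $G_\lambda$ is empty. ∎

**Lemma 6.** Let $\mathfrak a_1,\dots,\mathfrak a_h$ be admissible ideals, at least one of them trivial at $x$, and let $\kappa>0$. The function
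$$\psi(v)=\kappa A(v)+\log\sum_ie^{-v(\mathfrak a_i)}$$
attains a minimum on $\mathcal V_x$. For any minimizer $v$, put
$$p_i=\frac{e^{-v(\mathfrak a_i)}}{\sum_je^{-v(\mathfrak a_j)}},\qquad\mathfrak a=\prod\mathfrak a_i^{p_i/\kappa}.$$
Then $(X,\Delta,\mathfrak a)$ is lc at $x$, $\ v(\mathfrak a)=A(v)$, and $\psi(v)=-\sum p_i\log p_i$.

*Proof.* Take a good resolution. Retract a valuation to a monomial valuation for the induced snc divisor on $T'_j$. This preserves each $v(\mathfrak a_i)$, does not increase $A$, and can only enlarge the centre [JM]. So we are minimizing over finitely many closed orthants, on each of which $A$ and the $v(\mathfrak a_i)$ are linear.

A coordinate of log discrepancy zero comes from a divisor whose centre contains $W$, so it does not affect $\psi$. In the remaining coordinates $\psi$ is proper, since $\psi\ge\kappa A$. Hence the minimum is attained.

Differentiating $\psi(\lambda v)$ at $\lambda=1$ gives $v(\mathfrak a)=A(v)$. The formula for $\psi(v)$ follows.

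It remains to show $A_\Delta(E)\ge\operatorname{ord}_E\mathfrak a$ for every $E$ whose centre contains $x$. We may assume $\operatorname{ord}_E\mathfrak a>0$, so that the centre does not contain $W$. For $\eta>0$ put
$$\alpha=A(v)+\eta A_\Delta(E)>0,\qquad\lambda_i=v(\mathfrak a_i)+\eta\operatorname{ord}_E\mathfrak a_i .$$
For the indices with $\lambda_i>0$, choose rationals $0<\mu_i\le\lambda_i$ and a positive integer $q$ with all $q/\mu_i$ integral. Put $\mathfrak b=\sum\mathfrak a_i^{q/\mu_i}$, summing over these indices.

Suppose that $\mathfrak b^{\alpha/q}$ is mild. By Lemma 5(c), some $\mathfrak c=\prod\mathfrak a_i^{c_i/\mu_i}$ with $\sum c_i=\alpha$ is mild. By Lemma 5(a),
$$\alpha\le\sum c_i\lambda_i/\mu_i=v(\mathfrak c)+\eta\operatorname{ord}_E\mathfrak c<A(v)+\eta A_\Delta(E)=\alpha,$$
which is absurd.

So $\mathfrak b^{\alpha/q}$ is not mild. By Lemma 5(b) and rescaling, there is $w\in\mathcal V_x$ with $A(w)=\alpha$ and $w(\mathfrak b)\ge q$. The latter means $w(\mathfrak a_i)\ge\mu_i$ for all the chosen indices. Use $\psi(v)\le\psi(w)$ and let $\mu_i\to\lambda_i$. We get
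$$\psi(v)\le\kappa\big(A(v)+\eta A_\Delta(E)\big)+\log\sum_ie^{-v(\mathfrak a_i)-\eta\operatorname{ord}_E\mathfrak a_i}.$$
Equality holds at $\eta=0$, so the derivative of the right side there is nonnegative. This says $\kappa A_\Delta(E)\ge\sum p_i\operatorname{ord}_E\mathfrak a_i$. ∎

## 4. Making the point an lc centre

Keep the assumptions of §3. Suppose also that $X\subset\mathbb P^r\times Z$ is closed, with $Z$ affine and $H=\mathcal O_X(1)$. Suppose that $W$ lies in a fibre and has dimension $n\ge1$.

Let $R=\bigoplus R_m$ be the homogeneous coordinate ring of $W\subset\mathbb P^r$, and put $h(m)=\dim R_m$. Fix linear liftings of the $R_m$ to forms on $\mathbb P^r$. Nonzero subspaces $U$ and complete flags $\Phi$ of $R_m$ then define admissible ideals $\mathfrak a(U)$ and $\mathfrak a(\Phi)$ on $X$.

**Proposition 7.** Let $a$ be a positive integer. Assume:

- **(H1)** $\deg V\ge a^{\dim V}$ for every subvariety $V\subset W$ through $x$.
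- **(H2)** There is $0<\tau<n+1$ such that, for all large $m$, some complete flag $\Phi$ of $R_m$ makes $\big(X,\Delta,\mathfrak a(\Phi)^{\tau/(a\,m\,h(m))}\big)$ not lc at $x$.

Then there is an effective $D\sim_{\mathbb R}\theta H$, with $\theta<n/a$, such that $(X,\Delta+D)$ is lc at $x$ and has $\{x\}$ as an lc centre.

*Proof.* Put $\beta=a/(n+1)$. For $v\in\mathcal V$ define
$$Q_m(v)=\min_{(s_i)}\sum_ie^{-v(s_i)},\qquad\Psi_m(v)=\beta mA(v)+\log Q_m(v),$$
where $(s_i)$ runs over the bases of $R_m$. The minimum is attained by every basis adapted to the filtration defined by $v$.

### Step 1. A minimizer at $x$ also minimizes near $x$

*For $m\ge1$ there are $v_m\in\mathcal V_x$ and an open neighbourhood $\Omega_m$ of $x$ such that $\Psi_m(w)\ge\Psi_m(v_m)$ whenever $\operatorname{cen}(w)$ meets $\Omega_m$.*

Let $\mathcal F$ be the variety of complete flags of $R_m$. For $\Phi=(U_i)\in\mathcal F$, let $\psi_\Phi$ be the function of Lemma 6 for the ideals $\mathfrak a(U_i)$ and $\kappa=\beta m$. Then $\Psi_m=\min_\Phi\psi_\Phi$ pointwise on $\mathcal V$.

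Let $e_\Phi$ be the minimum of $\psi_\Phi$ on $\mathcal V_x$, and let $(p_i)$ be the weights of a minimizer. By Lemmas 3 and 6, the set
$$O_\Phi=\Big\{(z,\Phi')\in X\times\mathcal F:\ \Big(X,\Delta,\prod\mathfrak a(U_i')^{p_i/\kappa}\Big)\text{ is lc at }z\Big\}$$
is an open neighbourhood of $(x,\Phi)$. For $(z,\Phi')\in O_\Phi$ and $w\in\mathcal V_z$, concavity of the logarithm and Lemma 5(a) give
$$\psi_{\Phi'}(w)\ge\kappa A(w)-\sum p_i\,w(\mathfrak a(U_i'))-\sum p_i\log p_i\ge e_\Phi .$$

Finitely many $O_\Phi$ cover $\{x\}\times\mathcal F$. Since $\mathcal F$ is proper, they cover $\Omega_m\times\mathcal F$ for some neighbourhood $\Omega_m$ of $x$. Among these finitely many flags choose one with $e_\Phi$ smallest, and let $v_m$ minimize its $\psi_\Phi$.

### Step 2. The minimizers are not too small

*There is $\delta>0$ such that $\beta mA(v_m)\ge\delta$ for all large $m$.*

We first find a constant $C_0>0$ with
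$$v(s)\le C_0\,mA(v)\qquad(v\in\mathcal V_x,\ 0\ne s\in R_m,\ m\ge1). \tag{3}$$
Let $y\in T_j$ lie over $x$, and let $S$ be the smallest stratum of $(T_j,B_j)$ through $y$. It is smooth and projective. Its image is an lc centre through $x$ contained in $W$, so it equals $W$. Hence $s$ is nonzero on $S$. Intersecting with a very ample divisor on $S$ gives $\operatorname{mult}_y(s|_S)\le C_1m$, with $C_1$ independent of $y$, $s$ and $m$.

Choose $\varepsilon_0\in(0,1)$ such that all coefficients of the $B_j$ that are less than one are at most $1-\varepsilon_0$. Let $B_j^+$ be the positive part of $B_j$, and let $B_S$ be the boundary it induces on $S$ near $y$.

On a smooth variety, reduced snc divisors are lc, and so are effective divisors of multiplicity at most one. By convexity, $\big(S,B_S+\frac{\varepsilon_0}{C_1m}\operatorname{div}s\big)$ is lc at $y$. Repeated use of (F3) shows that $\big(T_j,B_j^++\frac{\varepsilon_0}{C_1m}\operatorname{div}s\big)$ is lc at $y$. This proves (3) with $C_0=C_1/\varepsilon_0$.

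Now take the flag $(U_i)$ in (H2), and the valuation $w$ that Lemma 5(b) provides for it. Rescale $w$ so that $mA(w)=\eta>0$. The numbers $w(\mathfrak a(U_i))$ lie in $[0,C_0\eta]$ and have mean at least $a\eta/\tau$. Since $e^{-\lambda}\le1-\lambda+\lambda^2/2$ for $\lambda\ge0$,
$$\Psi_m(v_m)-\log h(m)\le-\Big(\frac a\tau-\beta\Big)\eta+\frac{C_0^2\eta^2}2 .$$
For a fixed small $\eta$, the right side is a negative constant. By (3), the left side is at least $-C_0mA(v_m)$. This proves Step 2.

### Step 3. Choice of the degree

We have $\int_0^1\xi^ne^{\delta(1-\xi)}d\xi>1/(n+1)$. Choose real numbers $\nu>n$ and $q$ with
$$\int_0^1\xi^\nu e^{\delta(1-\xi)}d\xi>q>\frac1{n+1}.$$
Put $k_0=n+a^n$, and fix an integer $k>k_0$ with
$$\Big(1-\frac{k_0}k\Big)q>\frac1{n+1}. \tag{4}$$

Let $b_0=1$ and $b_j=\exp\Psi_{jk}(v_{jk})$ for $j\ge1$. Comparison with a trivial valuation gives $0<b_j\le h(jk)=O(j^n)$. So the positive sequence $b_j/(j+1)^\nu$ tends to zero. Hence there are infinitely many $J$ such that
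$$b_j\ge\Big(\frac{j+1}{J+1}\Big)^\nu b_J\qquad(0\le j\le J).$$

For such a large $J$, put $m=Jk$ and $v=v_m$. Since $\Psi_{jk}(v)\ge\log b_j$, Step 2 gives
$$\frac{Q_{jk}(v)}{Q_m(v)}\ge\frac{b_j}{b_J}\,e^{\beta(m-jk)A(v)}\ge\Big(\frac{j+1}{J+1}\Big)^\nu e^{\delta(1-j/J)} .$$
The average of the right side over $0\le j<J$ tends to the integral above. So we can fix $J$ such that
$$\sum_{j=0}^{J-1}Q_{jk}(v)\ge qJ\,Q_m(v) \tag{5}$$
and, by (4),
$$am\Big(1-\frac{k_0}k\Big)q>\beta m+\frac12 . \tag{6}$$

### Step 4. The centre of $v$ is $\{x\}$

Suppose that $V=\operatorname{cen}(v)$ has dimension $c\ge1$. Present $v$ as a monomial valuation along $C\subset T'$, with parameters $t=(t_i)$ and positive weights $u=(u_i)$.

Choose a general point of $C$, with image $z\in V$. Then $z\in\Omega_m$, the variety $V$ is smooth at $z$, and $C\to V$ is smooth at the chosen point. Choose linear forms $X_0,\dots,X_c$, with $X_0(z)\neq0$, such that $y_i=X_i/X_0$ are local coordinates of $V$ centred at $z$. Complete $t,y$ to local coordinates $(t,t',y)$ on $T'$. Near the chosen point, $B'$ is supported on $\prod t_i=0$.

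For $0\neq s\in R_j$, expand $s/X_0^j$ in monomials $t^\alpha (t')^{\alpha'}y^\gamma$. Then $v(s)$ is the least value of $u\cdot\alpha$ that occurs. Order the monomials first by $u\cdot\alpha$, then by $|\gamma|$, then lexicographically. The *leading exponent* of $s$ is that of its smallest monomial. Leading exponents add under multiplication.

By Gaussian elimination, $R_j$ has a basis with distinct leading exponents. Such a basis realizes all leading exponents of $R_j$ and is adapted to $v$. For $\omega=(\alpha,\alpha')$, let $I_j(\omega)\subset\mathbb N^c$ be the set of $\gamma$ such that $(\omega,\gamma)$ is a leading exponent of $R_j$. Put $\rho_j(\omega)=\rho(I_j(\omega))$. Then
$$c!\,Q_j(v)=\sum_\omega e^{-u\cdot\alpha}\rho_j(\omega)^c. \tag{7}$$

Let $(s_i)$ be such a basis of $R_m$. Let $\gamma_i$ be the $y$-part of the leading exponent of $s_i$, and put $p_i=e^{-v(s_i)}/Q_m(v)$.

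*Upper bound.* Give $t,t',y$ the weights $u,0,\eta$ respectively. This defines $w_\eta\in\mathcal V_z$ with $A(w_\eta)=A(v)+c\eta$. For small $\eta>0$ we have $w_\eta(s_i)=v(s_i)+\eta|\gamma_i|$. By Step 1,
$$\Psi_m(v)\le\Psi_m(w_\eta)\le\beta m\big(A(v)+c\eta\big)+\log\sum_ie^{-v(s_i)-\eta|\gamma_i|}.$$
The outer terms agree at $\eta=0$. Differentiating there gives
$$\sum p_i|\gamma_i|\le c\beta m. \tag{8}$$

*Lower bound.* Let $h_V$ be the Hilbert function of $V$. If $s\in R_j$ is nonzero on $V$, its leading monomial occurs in its restriction to $C=\{t=0\}$. That restriction is pulled back from $V$, so it is a series in $y$ alone. Therefore $\#I_j(0)\ge h_V(j)$.

Take a general linear Noether normalization of the coordinate ring of $V$, and one more general linear form $\ell$. The powers $\ell^i$ with $0\le i<\deg V$ are linearly independent over the normalizing polynomial ring. By (H1), for $j\ge a^c$,
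$$h_V(j)\ge\sum_{i=0}^{a^c-1}\binom{j-i+c}c\ge\frac{a^c(j-a^c)^c}{c!}.$$
Thus $\rho_{k-c}(0)\ge a(k-k_0)$.

The forms $X_0,\dots,X_c$ show that $I_1(0)$ contains $0$ and the unit vectors. Hence $I_c(0)\supset\{0,1\}^c$, and
$$I_{j+k}(\omega)\supset I_j(\omega)+I_{k-c}(0)+\{0,1\}^c .$$
If $I_j(\omega)$ is nonempty, (2) gives $\rho_{j+k}(\omega)\ge\rho_j(\omega)+a(k-k_0)$. So, whether or not it is empty,
$$\rho_{j+k}(\omega)^{c+1}\ge\rho_j(\omega)^{c+1}+(c+1)\,a(k-k_0)\,\rho_j(\omega)^c .$$

Sum this over $j=0,k,\dots,(J-1)k$. Using (1), (7) and (5), we obtain
$$\begin{aligned}\sum_ie^{-v(s_i)}\Big(|\gamma_i|+\frac c2\Big)&\ge\frac c{(c+1)\,c!}\sum_\omega e^{-u\cdot\alpha}\rho_m(\omega)^{c+1}\\&\ge c\,a(k-k_0)\sum_{j=0}^{J-1}Q_{jk}(v)\\&\ge c\,am\Big(1-\frac{k_0}k\Big)q\,Q_m(v).\end{aligned}$$
Divide by $c\,Q_m(v)$ and apply (8). The result contradicts (6). Hence $\operatorname{cen}(v)=\{x\}$.

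### Step 5. The divisor

Let $\sigma$ be the $k$-th power of a linear form not vanishing at $x$, so that $v(\sigma)=0$. Any two filtrations of a finite-dimensional vector space have a common adapted basis. Choose a new basis $(s_i)$ of $R_m$ adapted both to $v$ and to the subspaces $\sigma^jR_{m-jk}$, $0\le j\le J$.

Write $s_i=\sigma^{j_i}s_i'$ with $j_i\le J$ maximal, and lift $s_i'$ to a form $g_i$ of degree $m-kj_i$. Apply Lemma 6, with $\kappa=\beta m$, to the ideals of the divisors of $\sigma^{j_i}g_i$ on $X$. The corresponding function $\psi$ satisfies $\psi\ge\Psi_m$, with equality at $v$. So $v$ minimizes $\psi$ on $\mathcal V_x$. Put
$$p_i=\frac{e^{-v(s_i)}}{Q_m(v)},\qquad D=\frac1{\beta m}\sum_ip_i\operatorname{div}(g_i).$$

Since $\sigma(x)\ne0$, the divisor $D$ agrees near $x$ with the $\mathbb R$-ideal of Lemma 6. Thus $(X,\Delta+D)$ is lc at $x$ and $v(D)=A(v)$. By Lemma 5(a) and Step 4, $\{x\}$ is an lc centre.

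For each $j$, the elements $s_i/\sigma^j$ with $j_i\ge j$ form a basis of $R_{m-jk}$. By (5),
$$\sum_ip_ij_i=\sum_{j=1}^J\ \sum_{i:\,j_i\ge j}p_i\ge\sum_{j=1}^J\frac{Q_{m-jk}(v)}{Q_m(v)}\ge qJ .$$
So $D\sim_{\mathbb R}\theta H$ with
$$\theta=\frac{m-k\sum p_ij_i}{\beta m}\le\frac{(n+1)(1-q)}a<\frac na .\qquad∎$$

## 5. Proof of Theorem 2

We may assume that $Z$ is affine. We may also assume $W_0\ne X$. Otherwise replace the data by
$$\big(X\times\mathbb A^1,\ \Delta\times\mathbb A^1+X\times\{0\}\big),\qquad f\times\mathrm{id},\qquad(x,0),$$
and pull back $M$ and $N$. The minimal centre becomes $X\times\{0\}$. The hypotheses are unchanged, and the conclusion restricts to $X\times\{0\}$.

Let $\mathfrak m=\mathfrak m_{f(x)}\mathcal O_X$. Call $\Delta'\ge\Delta$ a *vertical cut* if

- $\Delta'-\Delta\sim_{\mathbb R}0$,
- $(X,\Delta')$ is lc at $x$, and
- its minimal lc centre through $x$ lies in $F_0$.

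Vertical cuts exist. If $f(W_0)$ is a point, take $\Delta'=\Delta$. Otherwise apply (F4) to $\mathfrak m^c$, where $c$ is the lc threshold of $\mathfrak m$ at $x$. Then $W_0$ is still an lc centre, and there is an lc centre through $x$ inside the fibre. By (F1), the minimal centre lies in both.

If the minimal centre of some vertical cut is $\{x\}$, Lemma 4 finishes the proof. In particular we may assume $d>0$.

Choose a positive integer $a$, divisible by $d$, such that $H=(a/d)N$ is Cartier and embeds $X$ in $\mathbb P^r\times Z$. Then
$$\deg V\ge a^{\dim V}\quad\text{for all subvarieties }V\subset F_0\text{ through }x. \tag{9}$$

### 5.1. Flags at a smooth point

Let $W\subset F_0$ be a subvariety of dimension $n\ge1$, and define $R_m$ and $h(m)$ as in §4. For a smooth point $z\in W$, choose a complete flag $\Phi_{z,m}=(U_i)$ of $R_m$ refining the filtration by $\operatorname{mult}_z$.

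Apply (1) to the leading exponents for a graded monomial order at $z$. This gives
$$\sum_i\operatorname{mult}_z(U_i)\ge h(m)\mu_m,\qquad\mu_m:=\frac n{n+1}\big(n!\,h(m)\big)^{1/n}-\frac n2, \tag{10}$$
where $\operatorname{mult}_z(U_i)$ is the least multiplicity of a member of $U_i$. The number $\mu_m$ does not depend on $z$, and
$$\lim_{m\to\infty}\frac{\mu_m}m=\frac n{n+1}(\deg W)^{1/n}. \tag{11}$$

### 5.2. The case of excess degree

*Let $\Delta'$ be a vertical cut whose minimal centre $W$ has dimension $n\geq1$. Suppose that $n<d$, or that $n=d$ and $\deg W>a^d$. Then $M$ is $f$-generated at $x$.*

Put $a'=an/d$. This is a positive integer, $H=(a'/n)N$, and $\deg W>(a')^n$. We apply §§3–4 to $(X,\Delta')$ and $a'$. Condition (H1) follows from (9).

To check (H2), use (11) to choose $\tau<n+1$ with $\tau\mu_m/(a'm)>n$ for all large $m$. For general $z\in W$, there is a point of $T_1\setminus\operatorname{Supp}B_1$ over $z$ at which $T_1\to W$ is smooth. Give weight one to the pull-backs of $n$ local coordinates of $W$ at $z$. This defines $w\in\mathcal V_z$ with $A(w)=n$ and $w(s)=\operatorname{mult}_zs$.

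By (10) and Lemma 5(a), the triple
$$\big(X,\Delta',\mathfrak a(\Phi_{z,m})^{\tau/(a'\,m\,h(m))}\big)$$
is not lc at $z$. By Lemma 3 and properness of the flag variety, the set of points at which some flag has this property is closed. It therefore contains $x$, which proves (H2).

Proposition 7 now gives $D\sim_{\mathbb R}\lambda N$, with $\lambda<1$, such that $(X,\Delta'+D)$ is lc at $x$ with $\{x\}$ as an lc centre. The divisor
$$M-(K_X+\Delta'+D)\sim_{\mathbb R}\big(M-(K_X+\Delta)-N\big)+(1-\lambda)N \tag{12}$$
is $f$-ample, so Lemma 4 applies. This proves the assertion, and hence Theorem 2 in case (i).

### 5.3. The case of a jumping fibre

Assume (ii). Then $f(W_0)$ is not a point. Until the last paragraph, the notation of §3 refers to $(X,\Delta)$ and $W_0$. In particular $\mathfrak m$ is admissible.

**An algebraic relation.** Choose general linear forms $X_0,\dots,X_d$ and put $y_i=X_i/X_0$. The map $y=(y_1,\dots,y_d)$ is generically étale on each $d$-dimensional component of $F_0$ through $x$.

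By (ii), the restrictions of the $y_i$ to $W_0$ are algebraically dependent over $\mathbb C(f(W_0))$. So there is a nonzero polynomial $P$, with coefficients in the coordinate ring of $f(W_0)$, such that
$$P(y)=0\quad\text{on }W_0 .$$
Choose a subspace $\Lambda\subset\mathcal O(Z)$ that maps isomorphically onto the span of these coefficients. We regard $P$ as having coefficients in $\Lambda$. Every complete flag $\Xi$ of $\Lambda$ defines an admissible ideal $\mathfrak a(\Xi)$ on $X$.

**A family of cuts.** Each $\mathfrak a(\Xi)$ has positive lc threshold at $x$. By Lemma 3 and quasi-compactness of the flag variety, there is $\varepsilon\in(0,1)$ such that $(X,\Delta,\mathfrak a(\Xi)^{2\varepsilon})$ is lc at $x$ for all $\Xi$. Then every $\mathfrak a(\Xi)^\varepsilon$ is mild.

Let $c(\Xi)>0$ be the lc threshold of $\mathfrak m$ at $x$ with respect to $(X,\Delta,\mathfrak a(\Xi)^\varepsilon)$. The sets $\{\Xi':c(\Xi')\ge c(\Xi)\}$ are open by Lemma 3. Taking a finite subcover shows that $c(\Xi)$ attains a minimum $c$ at some $\Xi_0$. Put
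$$\mathfrak c_\Xi=\mathfrak a(\Xi)^\varepsilon\,\mathfrak m^c .$$
All the triples $(X,\Delta,\mathfrak c_\Xi)$ are lc at $x$, and $\mathfrak c_{\Xi_0}$ is not mild.

By Lemma 5(a) and (b), there is a prime divisor $S$ on a smooth model $T'$ of some $T_j$ such that $v=\operatorname{ord}_S$ lies in $\mathcal V_x$ and
$$v(\mathfrak c_{\Xi_0})=A(v)>0 .$$
Since $\varepsilon\,v(\mathfrak a(\Xi_0))\le A(v)/2$, we have $v(\mathfrak m)>0$. Thus $W:=\operatorname{cen}(v)$ lies in $F_0$.

Let $\mathcal P$ be the projective variety of complete flags of $\Lambda$ that refine the filtration by $v$. These flags maximize $v(\mathfrak a(\Xi))$. By Lemma 5(a), for every $\Xi\in\mathcal P$ we have $v(\mathfrak c_\Xi)=A(v)$, and $W$ is an lc centre of $(X,\Delta,\mathfrak c_\Xi)$.

So (F4) turns each such $\mathfrak c_\Xi$ into a vertical cut whose minimal centre lies in $W$. If $\dim W<d$, we are done by §5.2 or Lemma 4. Assume from now on that $\dim W=d$.

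**The gain at a general point.** Let $z\in W$ be general. Then $y_i'=y_i-y_i(z)$ are local coordinates of $W$ at $z$, and $u_z=P(y(z))\in\Lambda$ is nonzero.

Choose a smooth point of $S$ over $z$ at which $S\to W$ is smooth and through which no component of $B'$ other than $S$ passes. Let $t$ be a local equation of $S$ there. Then $t,y_1',\dots,y_d'$ are part of a system of local coordinates on $T'$.

Choose $\Xi_z\in\mathcal P$ having
$$\Lambda_z=\mathbb Cu_z+\{u\in\Lambda:v(u)>v(u_z)\}$$
as one of its members. For a real number $K\ge1$, let $w\in\mathcal V_z$ be the monomial valuation with weight $K$ on $t$ and weight one on each $y_i'$. Then
$$A(w)=KA(v)+d,$$
and $w\ge Kv$ on regular functions.

Near $z$ on $W_0$, we have $u_z=P(y(z))-P(y)\in(y_1',\dots,y_d')$. So every monomial in the expansion of $u_z$ on $T'$ is divisible both by $t^{v(u_z)}$ and by some $y_i'$. Hence $w(\mathfrak a(\Lambda_z))\ge Kv(\mathfrak a(\Lambda_z))+1$, and
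$$w(\mathfrak c_{\Xi_z})\ge KA(v)+\varepsilon. \tag{13}$$

Now use the notation of §5.1 for $W$. If $\tilde s$ lifts $0\neq s\in R_m$, then the restriction of $\tilde s$ to $S$ is the pull-back of $s$. Therefore $w(\tilde s)\ge\min\{K,\operatorname{mult}_zs\}$. Given $z$ and $m$, take $K$ large. By (10),
$$w(\mathfrak a(\Phi_{z,m}))\ge h(m)\mu_m. \tag{14}$$

By (9) and (11), we can choose $\tau<d+1$ and $m_0$, both independent of $z$, such that $\tau\mu_m/(am)>d-\varepsilon$ for $m\ge m_0$. For these $m$, (13), (14) and Lemma 5(a) show that
$$\big(X,\ \Delta,\ \mathfrak c_{\Xi_z}\cdot\mathfrak a(\Phi_{z,m})^{\tau/(a\,m\,h(m))}\big)\quad\text{is not lc at }z. \tag{15}$$

**Specialization to $x$.** The flags $\Xi_z$ do not depend on $m$. Since $\mathcal P$ is proper, the Zariski closure of $\{(z,\Xi_z)\}$ in $W\times\mathcal P$ maps onto $W$. Choose a point $(x,\Xi_*)$ in this closure.

Fix $m\ge m_0$. Consider the set of $(z,\Xi)\in W\times\mathcal P$ such that, for some complete flag $\Phi$ of $R_m$, the triple
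$$\big(X,\ \Delta,\ \mathfrak c_\Xi\cdot\mathfrak a(\Phi)^{\tau/(a\,m\,h(m))}\big)$$
is not lc at $z$. This set is closed, by Lemma 3 and properness of the flag variety. By (15), it contains $(x,\Xi_*)$.

Let $\Delta'$ be a vertical cut obtained from $\mathfrak c_{\Xi_*}$ by (F4). If its minimal centre is smaller than $W$, we conclude by §5.2 or Lemma 4. Otherwise its minimal centre is $W$. Since $\Delta'-\Delta$ has at least the order of $\mathfrak c_{\Xi_*}$ along every divisor, we have just verified (H2) for $(X,\Delta')$ and $a$. Condition (H1) is (9).

Proposition 7 gives $D\sim_{\mathbb R}\lambda N$, with $\lambda<1$, such that $(X,\Delta'+D)$ is lc at $x$ and has $\{x\}$ as an lc centre. By (12) and Lemma 4, $M$ is $f$-generated at $x$. This completes the proof of Theorem 2. ∎
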